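# Polynomial Inapproximability of Transitive-Closure Spanners

Claude

*Autonomous unpublished manuscript*

## Abstract

A $k$-transitive-closure spanner ($k$-TC-spanner) of a digraph has the same reachability relation as the digraph and joins every reachable pair by a path of at most $k$ edges. Bhattacharyya, Grigorescu, Jung, Raskhodnikova and Woodruff showed that, for constant $k\ge3$, the size of the sparsest one is hard to approximate within $2^{\log^{1-\epsilon}n}$ unless NP has quasipolynomial-time algorithms. Polynomial factors were known to be hard only under the Projection Games Conjecture. We prove polynomial hardness without that conjecture.

**Polynomial inapproximability.** For an absolute constant $c>0$ and $n^{\Omega(1)}\le k\le n^c$, no polynomial-time algorithm achieves ratio $n^c$ unless P = NP. This reduction is deterministic and does not use the PCP theorem. The same ratio is hard for $k$ as small as $(\log n)^{O(\log\log n)}$ unless NP = ZPP, and for every $k\to\infty$ under the Exponential Time Hypothesis (ETH). These results hold even if the algorithm may use stretch $k^{2-\epsilon}$.

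**Constant stretch.** For every constant $k\ge k_0(\epsilon)$, the factor $2^{\log^{1-\epsilon}n}$ is hard assuming only P ≠ NP. Under ETH, ratio $n^c$ requires time $n^{\Omega(\sqrt k)}$.

**Related problems.** The results extend to directed spanners and shortcut sets. We also show that Directed Steiner Forest has no polynomial-time $n^c$-approximation unless P = NP.

## 1 Introduction

Transitive-closure spanners are sparse digraphs that witness every reachability in a given digraph by a short path. Bhattacharyya et al. [6] identified them as the common object behind constructions in property testing, access control and data structures.

**Definition 1.1 (TC-spanner [6]).** A *TC-spanner* of a digraph $G$ is a digraph on the same vertices with the same transitive closure. Its *diameter* is the largest finite distance in it. A *$k$-TC-spanner* is one of diameter at most $k$, and $S_k(G)$ is the least number of edges in a $k$-TC-spanner of $G$.

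The problem $k$-TC-SPANNER asks for $S_k(G)$, and $k$ is called the *stretch*. It is the special case of DIRECTED $k$-SPANNER in which the input is transitively closed. We study whether the polynomial approximation ratios known for these problems are necessary.

### 1.1 Related Work

**Algorithms.** Berman et al. [5] give an $O(\sqrt n\log n)$-approximation for DIRECTED $k$-SPANNER for all $k$, and an $O(n^{2/3+\epsilon})$-approximation for DIRECTED STEINER FOREST. For $k\ge\sqrt n$, $k$-TC-SPANNER has an $O(\log n)$-approximation [6], so polynomial hardness requires some upper bound on $k$.

**Inapproximability.** The main theorem of [6] gives the factor $2^{\log^{1-\epsilon}n}$ for constant $k\ge3$, unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{\mathrm{polylog}\,n})$. The same factor is known under the same assumption for DIRECTED $k$-SPANNER with $3\le k\le n^{1-\delta}$ [13], and for DIRECTED STEINER FOREST [12]. For the latter, Dinur and Manurangsi [11] prove ETH-hardness within a power of the number of demands. To our knowledge, no factor polynomial in $n$ was known for any of these problems under P ≠ NP or ETH; see also the recent account in [15].

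The closest result is that of Chalermsook, Jiang, Mukhopadhyay and Nanongkai [7]. Assuming the Projection Games Conjecture, they rule out algorithms for TC-spanners and shortcut sets that lose a factor $n^\epsilon$ in both size and stretch. Their proof starts from Label Cover, for which a polynomial gap remains conjectural.

**Techniques we use.** Our path systems and their alternating product come from Hesse [14]. Making shortcuts outnumber the edges of the graph is an idea of [6], and composing hard gadgets along Hesse's paths appears in [7]. We use the inner-product extractor [8] and Johnson's counting argument for list recovery. The latter was applied to *online* directed network design in [15]. Our Fingerprint Lemma is close in spirit to Umans's use of dispersers for monotone minimization problems [19]. Appendix C uses a square-root recursion familiar from PCP composition [4, 9], together with theorems from [1, 17, 18].

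### 1.2 Our Contributions

**Polynomial inapproximability.** Our main result is the following.

**Theorem 1.2.** *There are absolute constants $c,C>0$ such that the following holds for every $\epsilon\in(0,1]$ and every $k=k(n)\le n^c$ computable in time $\mathrm{poly}(n)$. In each case below, no polynomial-time algorithm, given an $n$-vertex acyclic digraph $G$ and a number $\beta$, distinguishes*
$$S_k(G)\le\beta\qquad\text{from}\qquad S_{k^{2-\epsilon}}(G)>n^c\beta .$$

- *(a) $k\ge n^{\gamma}$ for some constant $\gamma>0$, and P ≠ NP.*
- *(b) $k\ge(\log n)^{(C/\epsilon)\log\log n}$, and NP ≠ ZPP.*
- *(c) $k\to\infty$, and ETH holds.*

Taking $\epsilon=1$ gives $n^c$-inapproximability of $k$-TC-SPANNER. Case (a) removes the conjecture from the bicriteria hardness of [7].

**Constant stretch.** For large constant $k$, we strengthen the theorem of [6] in two ways.

**Theorem 1.3.**

- *(a) For every $\epsilon\in(0,1)$ there is $k_0=O(1/\epsilon^2)$ such that, for every constant $k\ge k_0$, $k$-TC-SPANNER has no polynomial-time $2^{\log^{1-\epsilon}n}$-approximation unless P = NP.*
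- *(b) Under ETH, for every sufficiently large constant $k$, an $n^c$-approximation for $k$-TC-SPANNER requires time $n^{\Omega(\sqrt k)}$.*

| Setting of $k$ | Hard factor | Assumption | Previous work |
|---|---|---|---|
| constant $k\ge k_0(\epsilon)$ | $2^{\log^{1-\epsilon}n}$ | P ≠ NP | NP not in quasipolynomial time [6] |
| $k\to\infty$ | $n^c$ | ETH | |
| $k\ge(\log n)^{C\log\log n}$ | $n^c$ | NP ≠ ZPP | |
| $k\ge n^{\gamma}$ | $n^c$ | P ≠ NP | Projection Games Conjecture [7] |

*Table 1: Our inapproximability results for $k$-TC-SPANNER, with $k\le n^c$.*

**Related problems.** A *shortcut set* is a set of edges whose addition to $G$ gives a $k$-TC-spanner. In DIRECTED STEINER FOREST one seeks a cheapest subgraph connecting given ordered pairs of vertices.

**Corollary 1.4.** *The inapproximability results above also hold for DIRECTED $k$-SPANNER and for minimum shortcut sets. DIRECTED STEINER FOREST with edge costs in $\{0,1\}$ has no polynomial-time $n^c$-approximation unless P = NP.*

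**What remains open.** The natural goal is polynomial NP-hardness for every fixed $k\ge3$, and we do not reach it. For small constants such as $k=3$ we do not improve on [6]. Our constant $c$ is very small and far from the exponent $1/2$ of [5].

*Organization.* Section 2 explains the construction and derives the theorems from three statements, which are proved in Appendices A, B and C.

*Notation.* Logarithms are to base 2. A 3CNF formula has *size at most $m$* if it has at most $m$ variables and at most $m$ clauses. By sparsification [16], ETH implies that 3SAT on formulas of size $m$ requires time $2^{\Omega(m)}$.

## 2 Overview of Hardness Results for $k$-TC-SPANNER

### 2.1 The Construction and its Motivation

In a reduction from Label Cover, a path checks one constraint on two labels, so the gap is at most that of Label Cover. A longer path could check many labels in succession. We capture this with an intermediate problem.

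**Definition 2.1 (Path program).** A *path program of length $T$* has a set of variables, a label set $\Sigma$, a state set $Q$ and a multiset $\Omega$ of *tests*. A test $\omega$ specifies:

- variables $\alpha_1(\omega),\dots,\alpha_T(\omega)$;
- a label $a_t(\omega,e)$ for each step $t$ and state $e$;
- initial states, final states, and the permitted transitions from each step to the next.

A *run* of $\omega$ is a sequence of states $e_1,\dots,e_T$ obeying the last item. Lists $L(\alpha)\subseteq\Sigma$ *pass* $\omega$ if some run has $a_t(\omega,e_t)\in L(\alpha_t(\omega))$ for all $t$.

The program is *satisfiable* if some singleton lists pass all tests. It is *$K$-sound* if lists of size at most $K$ never pass more than half the tests. Its *size* is $\max(T,|\Omega|,|Q|,|\Sigma|)$.

**From 3SAT to path programs.** A test reads an assignment bit by bit and keeps fingerprints of the current prefix at two random points. Each fingerprint is checked against a list that depends on only one of the points.

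Only $O(K/\delta)$ prefixes agree with a $\delta$ fraction of the lists. A run that leaves this family for the first time has $O(K/\delta)$ choices, and each survives both checks with probability at most $\delta^2$. So all surviving runs follow a short list of assignments that does not depend on the random points.

We state this for many formulas at once. A *formula system* has variables whose labels are bit strings of a common length, and a multiset of 3CNF formulas. In each formula, some disjoint groups of bits are *tagged* with variables of the system. Lists pass a formula if it has a satisfying assignment in which every tagged group spells a label from the corresponding list. The system is *satisfiable* if some singleton lists pass all formulas. It is *$R$-sound* if lists of size at most $R$ never pass more than a quarter of them. A single formula without tags is a system, and it is $R$-sound exactly when it is unsatisfiable.

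**Lemma 2.2 (Fingerprint Lemma).** *Consider a system of $M$ formulas of size at most $m$. Let $b,K\ge1$ be integers, where $b$ divides the label length if there are tags. Put $t=\lceil3m/b\rceil$ and $R=80\,t\,2^bK^2$. In time $(MmR)^{O(1)}$ one can construct a path program of length $4t$ and size at most $M(mR)^{O(1)}$. It is satisfiable if the system is, and $K$-sound if the system is $R$-sound.*

**From path programs to spanners.** The difficulty is that a path in a graph has no memory. If a vertex representing a label is shared by many demands, a path through it forgets its state. If we make one copy of the vertex per state, a dishonest solution can use different labels for different states.

We therefore index the copies by *the state plus a one-time pad* that belongs to the demand. An honest solution buys every copy of the correct label. A dishonest one cannot tell which state a copy represents, so it must buy a noticeable fraction of the copies of any label it relies on.

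To keep a path on its own test and pad, we force it along a straight line in a grid and encode both in the direction of the line. We then replace each vertex by a gadget that is slow to cross unless many shortcuts are added to it.

**Theorem 2.3 (Spanner Reduction).** *Let $\Pi$ be a path program of length $T$ and size at most $B$ in which every test has a run. Let $q$ be a prime and $\Lambda\ge2$ an even integer with*
$$q^{24}\le B\qquad\text{and}\qquad (T\Lambda)^{200\log B/\log q}\le q.\tag{1}$$
*In time $B^{O(1)}$ one can construct an acyclic digraph $G$ with at most $B^{110}$ vertices, and a number $\beta\ge|E(G)|$, such that:*

1. *If $\Pi$ is satisfiable, then $S_{15T\Lambda}(G)\le\beta$.*
2. *If $\Pi$ is $q^{24}$-sound, then every TC-spanner of $G$ with at most $q\beta$ edges has diameter at least $\Lambda^2/20$.*

**Shorter programs.** A test that reads a whole assignment has polynomial length. For Theorem 1.2(b) we first make the formulas short.

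**Lemma 2.4 (Short Formula Lemma).** *A randomized polynomial-time algorithm maps a 3CNF formula $\varphi$ to a number $N=|\varphi|^{\Theta(1)}$ and a system of $N^{O(1)}$ formulas, each of size $(\log N)^{O(\log\log N)}$. If $\varphi$ is satisfiable, so is the system. Otherwise the system is $N$-sound with probability at least $1/2$.*

### 2.2 Proofs of the Main Theorems

*Proof of Theorem 1.2.* In each case we turn a formula $\varphi$ into a program of length $T$ that is satisfiable if $\varphi$ is, and $K$-sound otherwise. Its size will be at most $B=K^a$ for an absolute constant $a\ge1$. If some test has no run, then $\varphi$ is unsatisfiable and we reject.

Otherwise let $n=B^{110}$ and $k=k(n)$. Choose a prime $q\in[K^{1/25},K^{1/24}]$ and put $\Lambda=2\lfloor k/(30T)\rfloor$. We will arrange that
$$k^\epsilon>18000\,T^2.\tag{2}$$
Then $\Lambda\ge2$, $15T\Lambda\le k$ and $\Lambda^2/20>k^{2-\epsilon}$. Also $T\Lambda\le n^c$ and $\log B/\log q\le25a$. So if $c$ is small enough in terms of $a$, then (1) holds and $q>2n^c$ for large $K$. Theorem 2.3, followed by padding to $n$ vertices with isolated vertices, gives the required gap.

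(a) Apply Lemma 2.2 to the single formula $\varphi$, of size $m$, with $b=1$ and $K=m^g$. Then $T=12m$, and (2) holds when the constant $g$ is large enough in terms of $\gamma$ and $\epsilon$.

(b) Apply Lemma 2.4, and then Lemma 2.2 with $b=1$ and $K=\lfloor N^{1/3}\rfloor$. For large $N$ we have $R\le N$. Also $T=(\log n)^{O(\log\log n)}$, so (2) holds for a suitable $C$. A distinguishing algorithm would put SAT in coRP, which implies NP = ZPP.

(c) Fix $\delta\in(0,1]$. Apply Lemma 2.2 to $\varphi$ with $b=\lceil\delta m\rceil$ and $K=2^b$. Then $T\le16/\delta$, so (2) holds for large $m$. An algorithm running in time $n^A$ would decide $\varphi$ in time $2^{O((A+1)\delta m)}$. For small $\delta$ this contradicts ETH. ∎

*Proof of Theorem 1.3.* For (b), repeat case (c) with $\epsilon=1$ and $\delta=2200/\sqrt k$. Then (2) holds, and ETH forces $A=\Omega(\sqrt k)$.

For (a), we use the following theorem of Dinur et al. [9], as stated in [10]. On inputs of length $N$, SAT has a PCP with $O(\log N)$ random bits, $T=O(1/\epsilon)$ queries, perfect completeness, soundness error $\delta=2^{-(\log N)^{1-\epsilon/3}}$, and alphabet size $\mathrm{poly}(1/\delta)$.

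View it as a path program of size $B=N^{O(1)}$. The states are tuples of answers, and the runs repeat one accepting, consistent tuple. Choosing a random label from each list shows that, on unsatisfiable inputs, the program is $K$-sound for $K=\lfloor(2\delta)^{-1/T}\rfloor$.

Take any constant $k>18000T^2$, and choose $q$ and $\Lambda$ as above. Since $\log q=\Omega((\log N)^{1-\epsilon/3})$, condition (1) holds for large $N$. Moreover, $q>2\cdot2^{\log^{1-\epsilon}n}$. Theorem 2.3 completes the proof. ∎

The same argument shows that the sliding scale conjecture [2] would give polynomial hardness for all large constant $k$.

*Proof of Corollary 1.4.* For directed spanners, pass to the transitive closure. For shortcut sets, use $|E(G)|\le\beta$, which loses at most a factor of two in the gap. Directed Steiner Forest is treated at the end of Appendix B.2. ∎

## References

1. S. Arora, C. Lund, R. Motwani, M. Sudan, M. Szegedy. Proof verification and the hardness of approximation problems. *JACM*, 1998.
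2. M. Bellare, S. Goldwasser, C. Lund, A. Russell. Efficient probabilistically checkable proofs and applications to approximation. *STOC*, 1993.
3. E. Ben-Sasson, D. Carmon, Y. Ishai, S. Kopparty, S. Saraf. Proximity gaps for Reed–Solomon codes. *FOCS*, 2020.
4. E. Ben-Sasson, M. Sudan. Short PCPs with polylog query complexity. *SIAM J. Comput.*, 2008.
5. P. Berman, A. Bhattacharyya, K. Makarychev, S. Raskhodnikova, G. Yaroslavtsev. Approximation algorithms for spanner problems and Directed Steiner Forest. *Inf. Comput.*, 2013.
6. A. Bhattacharyya, E. Grigorescu, K. Jung, S. Raskhodnikova, D. Woodruff. Transitive-closure spanners. arXiv:0808.1787; *SIAM J. Comput.*, 2012.
7. P. Chalermsook, Y. Jiang, S. Mukhopadhyay, D. Nanongkai. Shortcuts and transitive-closure spanners approximation. arXiv:2502.08032.
8. B. Chor, O. Goldreich. Unbiased bits from sources of weak randomness and probabilistic communication complexity. *SIAM J. Comput.*, 1988.
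9. I. Dinur, E. Fischer, G. Kindler, R. Raz, S. Safra. PCP characterizations of NP: toward a polynomially-small error-probability. *Comput. Complexity*, 2011.
10. I. Dinur, P. Harsha, G. Kindler. Polynomially low error PCPs with polyloglog $n$ queries via modular composition. *STOC*, 2015; arXiv:1505.06362.
11. I. Dinur, P. Manurangsi. ETH-hardness of approximating 2-CSPs and Directed Steiner Network. arXiv:1805.03867.
12. Y. Dodis, S. Khanna. Design networks with bounded pairwise distance. *STOC*, 1999.
13. M. Elkin, D. Peleg. The hardness of approximating spanner problems. *Theory Comput. Syst.*, 2007.
14. W. Hesse. Directed graphs requiring large numbers of shortcuts. *SODA*, 2003.
15. G. Hoppenworth, Y. Long, S. Mahabadi, J. Tarnawski. Hardness of online Directed Steiner Network. arXiv:2609.22605.
16. R. Impagliazzo, R. Paturi, F. Zane. Which problems have strongly exponential complexity? *JCSS*, 2001.
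17. I. Kalev, A. Ta-Shma. Unbalanced expanders from multiplicity codes. *RANDOM*, 2022.
18. A. Polishchuk, D. Spielman. Nearly-linear size holographic proofs. *STOC*, 1994.
19. C. Umans. Hardness of approximating $\Sigma_2^p$ minimization problems. *FOCS*, 1999.

## Appendix A. Proof of the Fingerprint Lemma

Choose a prime $p\in(3mR^2,6mR^2]$. Give each clause two new bits $s_1,s_2$, and replace it by the equation
$$(\text{sum of its three literals})-s_1-s_2-1=0.$$
Order the bits of each formula so that the tagged groups come first, one after another. After padding, an assignment is a string $u=(u_1,\dots,u_t)$ of $b$-bit *blocks*, which we view as elements of $\mathbb F_p$.

For a formula $\psi$, let $P_{\psi,u}(X)=\sum_j\Delta_jX^j$, where $\Delta_j$ is the left side of its $j$-th equation. This polynomial has degree at most $m$, and it is zero over $\mathbb F_p$ exactly when $u$ solves all the equations. It is a fixed polynomial plus one term for each block of $u$. For a string of blocks $w$, put $h_x(w)=\sum_iw_ix^i$.

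**The program.** A *name* is a formula or a variable of the system. The variables of the program are triples $(\nu,i,x)$, where $\nu$ is a name, $i\le t$ and $x\in\mathbb F_p$. The labels are elements of $\mathbb F_p$.

There is a test $(\psi,x,y)$ for each formula $\psi$ and all $x,y\in\mathbb F_p$. It guesses $u$ one block at a time. Its state consists of five field elements:

- $h_x$ and $h_y$ of the prefix of $u$ read so far;
- $h_x$ and $h_y$ of the part of the current tagged group read so far;
- the partial sum for $P_{\psi,u}(x)$.

After guessing block $i$, the test stays in the same state for four steps. It checks the first two elements against the variables $(\psi,i,x)$ and $(\psi,i,y)$. If block $i$ is the $j$-th block of a group tagged $\alpha$, it checks the next two against $(\alpha,j,x)$ and $(\alpha,j,y)$. Otherwise it repeats the first two checks. A state is final if its last element is zero.

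There are $Mp^2$ tests and $p^5$ states. If the system is satisfiable, the fingerprints of prefixes of its labels and of the corresponding solutions pass every test.

**Soundness.** Fix lists of size at most $K$, and let $\delta=2K/R$. A string $w$ of $i\ge1$ blocks is *heavy for $\nu$* if $h_x(w)\in L(\nu,i,x)$ for at least $\delta p$ values of $x$. The empty string is also heavy.

Fewer than $R$ strings of each length are heavy for $\nu$. Indeed, $R$ such strings would give at least $R\delta p=2Kp$ pairs $(w,x)$ with $h_x(w)\in L(\nu,i,x)$. Two distinct strings have the same fingerprint at no more than $t$ points. So the number of these pairs is at most $Kp+R^2t/2<2Kp$, a contradiction.

Give each variable of the system the list of its heavy strings of full length. These lists pass at most a quarter of the formulas. Fix a formula $\psi$ that they do not pass, and choose $x,y$ at random. There are two bad events.

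1. For $\psi$ or one of its tags, some non-heavy string that extends a heavy string by one block passes its checks at both $x$ and $y$. There are at most $2tR2^b$ candidates, so the probability is at most $2tR2^b\delta^2=1/10$.
2. Some string $u$ of $t$ blocks is heavy for $\psi$ and has $P_{\psi,u}\ne0$ but $P_{\psi,u}(x)=0$. The probability is at most $Rm/p\le1/10$.

Suppose neither occurs, and a run with string $u$ passes. By induction on prefixes, $u$ is heavy for $\psi$, and each tagged group is heavy for its tag. Since the last state is final, $u$ solves the equations. This contradicts the choice of $\psi$. So the lists pass at most a $1/4+2/10<1/2$ fraction of the tests. ∎

## Appendix B. Proof of the Spanner Reduction

Put $\ell=2T+1$ and $\lambda=\log B/\log q\ge24$. Condition (1) gives $q\ge(T\Lambda)^{4800}$, so $q$ exceeds $400T$, $20\Lambda$ and $\ell\Lambda+1$.

### B.1 Lines and Types

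The *line system of dimension $d$ and range $r$* consists of a group $Z$ of *addresses* and a set $V\subseteq Z$ of *directions*:
$$Z=\mathbb Z_{rq}^{\,d}\times\mathbb Z_{rdq^2},\qquad V=\{(y,\|y\|^2):y\in\{0,\dots,q-1\}^d\}.$$

**Fact B.1.** *If $1\le j\le r$ and directions satisfy $v_1+\dots+v_j=jv$ in $Z$, then every $v_i$ equals $v$.*

*Proof.* No coordinate wraps around, so the equality holds over the integers. Write $v_i=(y_i,\|y_i\|^2)$ and $v=(y,\|y\|^2)$. Expanding gives $\sum_i\|y_i-y\|^2=0$. ∎

We use two line systems, both with $d\le36\lambda$ and $r\le4T\Lambda^2\le(T\Lambda)^4$. For both,
$$|Z|/|V|=r^{d+1}dq^2\le(T\Lambda)^{5d+4}q^2\le q^3.\tag{3}$$

Let $q^b$ be the least power of $q$ that is at least $10B^2$, so $q^b\le B^3$. Repeat the tests as evenly as possible until there are $q^b$ of them, and identify $\Omega$ with $\mathbb F_q^b$. Each original test now occurs at least $10B$ times. If $\Pi$ was $q^{24}$-sound, lists of size at most $q^{24}$ now pass at most a $0.55$ fraction of the tests.

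The first line system $(Z,V)$ has dimension $10b$ and range $\ell\Lambda$. Let $\mathbb F$ be the field of order $q^{2b}$, identified as a vector space with $\mathbb F_q^b\times\mathbb F_q^b$. Reducing the first $10b$ coordinates modulo $q$ gives a surjective homomorphism $z\mapsto(z_1,\dots,z_5)$ from $Z$ to $\mathbb F^5$, which is bijective on $V$. Define
$$\chi(z)=z_1z_2+z_3z_4+z_5.$$
The *type* of a direction $v$ is $\chi(v)=(\omega,\pi)$. It consists of a test $\omega$ and a *pad* $\pi\in\mathbb F_q^b$. Each type has exactly $|V|/|\mathbb F|$ directions.

**Lemma B.2 (Mixing Lemma).** *Let $A,A'\subseteq Z$ have densities $\mu,\mu'$, and fix a type $\tau$. For a uniform address $z$ and an independent uniform direction $v$ of type $\tau$,*
$$\Pr[z\in A,\ z+v\in A']\le q^3\,(\mu\mu'+1/|\mathbb F|).$$

*Proof.* Let $z,z'$ be independent uniform addresses. We can write $\chi(z'-z)=f(z)+f'(z')-\langle z,z'\rangle$, where
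$$\langle z,z'\rangle=z_1z_2'+z_2z_1'+z_3z_4'+z_4z_3'$$
is nondegenerate on $\mathbb F^4$.

Let $\psi$ be a nontrivial additive character of $\mathbb F$. For functions $g,g'$ on $\mathbb F^4$ bounded by 1, Cauchy–Schwarz and Parseval give
$$|\mathbb E\,g(z)g'(z')\psi(\langle z,z'\rangle)|\le|\mathbb F|^{-2}.$$
Averaging over fibres extends this to functions on $Z$. Expanding the indicator of $\chi(z'-z)=\tau$ in characters therefore yields
$$\Pr[z\in A,\ z'\in A',\ \chi(z'-z)=\tau]\le\mu\mu'/|\mathbb F|+|\mathbb F|^{-2}.$$
Each pair $(z,v)$ counted in the lemma gives a distinct such pair $(z,z+v)$. There are $|Z||V|/|\mathbb F|$ pairs $(z,v)$ in all, so (3) finishes the proof. ∎

### B.2 The Routing Graph

**Masks.** Let $\deg_t(\alpha)$ be the number of tests with $\alpha_t(\omega)=\alpha$. At step $t$ we consider only variables with $\deg_t(\alpha)>0$, and for them $\deg_t(\alpha)\ge|Q|$.

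Let $b_{t,\alpha}\le b$ be least with $q^{b_{t,\alpha}}\ge\deg_t(\alpha)$. The *masks* for $(t,\alpha)$ are the elements of $\mathbb F_q^{b_{t,\alpha}}$. Fix an injection of $Q$ into the masks. Write $e\oplus\pi$ for the image of $e$ plus the first $b_{t,\alpha}$ coordinates of $\pi$.

**Vertices.** The digraph $D$ has layers $0,\dots,\ell\Lambda$. Each layer whose index is divisible by $\ell$ contains one *junction* for each address. Consecutive junction layers bound a *block*, so there are $\Lambda$ blocks. Inside a block, for $t=1,\dots,T$ in order, there are two layers:

- a layer of *state vertices* $(z,\omega,e)$;
- a layer of *query vertices* $(z,\alpha,a,m)$, where $a$ is a label and $m$ is a mask for $(t,\alpha)$.

**Edges.** For each address $z$ and each direction $v$, of type $(\omega,\pi)$, every block has the following edges from address $z$ to address $z+v$ in the next layer.

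- The opening junction points to $(\omega,e)$ for each initial state $e$.
- At step $t$, the state vertex $(\omega,e)$ points to the query vertex $(\alpha_t(\omega),a_t(\omega,e),e\oplus\pi)$.
- This query vertex points to $(\omega,e')$ for each permitted transition from $e$ to $e'$. If $t=T$, it instead points to the closing junction, provided $e$ is final.

The map $e\mapsto e\oplus\pi$ is injective. Hence the paths that cross a block from a given junction in constant direction $v$ correspond exactly to the runs of $\omega$.

Each block also has a *bypass arc* from opening junction $z$ to closing junction $z'$ whenever $z'-z$ is a sum of $\ell$ directions but is not $\ell v$ for any direction $v$.

The number $|D|$ of vertices is at most $(\ell\Lambda+1)\cdot|Z|\cdot q|\Omega|B\le B^{35}$.

**Demands.** For $z\in Z$ and $v\in V$, the *demand* $(z,v)$ goes from junction $z$ in the first layer to junction $z+\ell\Lambda v$ in the last. It has a path, because every test has a run. By Fact B.1, all its paths have constant direction $v$ and use no bypass arc. Consequently, *each edge of $D$ lies on paths of at most one demand*.

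Put $U=\Lambda|\Omega||Z|$ and $\kappa=q^{10}$. The number of demands is $|Z||\Omega|^{10}>20\kappa U$.

**Lemma B.3 (Honest Routing Lemma).** *If $\Pi$ is satisfiable, there is a vertex set $X$ with $|X|\le q^2U$ that contains all junctions and has the following property. For every block, address $z$ and direction $v$, some path inside $X$ crosses the block from $z$ to $z+\ell v$ in constant direction $v$.*

*Proof.* Fix a satisfying assignment and a passing run of each test. At every address, take the state vertices of these runs, and the query vertices of the assigned labels with all masks. Since $\sum_\alpha q^{b_{t,\alpha}}\le q|\Omega|$, the total including junctions is at most $(2+T(q+1))U\le q^2U$. ∎

**Lemma B.4 (Masking Lemma).** *Let $\Pi$ be $q^{24}$-sound and let $|X|\le\kappa U$. For at least a $1/20$ fraction of the demands, every path of the demand has at least $\Lambda/20$ vertices outside $X$.*

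*Proof.* At least $\Lambda/2$ blocks contain at most $2\kappa|\Omega||Z|$ state and query vertices of $X$. Fix such a block.

Let $\sigma_t(\alpha,a)$ be the fraction of pairs $(z,m)$ for which the step-$t$ query vertex $(z,\alpha,a,m)$ lies in $X$. Put $\rho_t(\alpha)=\sum_a\sigma_t(\alpha,a)$ and $\eta=1/(20\kappa q^3)$. Define
$$L(\alpha)=\{a:\ \rho_t(\alpha)\le20\kappa\text{ and }\sigma_t(\alpha,a)\ge\eta\text{ for some }t\}.$$
These lists have size at most $20\kappa T/\eta=400Tq^{23}\le q^{24}$.

Choose a random demand, with direction $v$ of type $(\omega,\pi)$. The type is uniform, and the address of the demand in any fixed layer is uniform and independent of $v$. Consider three events.

*(i) The lists pass $\omega$.* This has probability at most $0.55$.

*(ii) $\rho_t(\alpha_t(\omega))>20\kappa$ for some $t$.* Since $\deg_t(\alpha)\le q^{b_{t,\alpha}}$,
$$\mathbb E_\omega\sum_t\rho_t(\alpha_t(\omega))=\sum_{t,\alpha}\frac{\deg_t(\alpha)}{|\Omega|}\,\rho_t(\alpha)\le2\kappa.$$
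So this event has probability at most $0.1$.

*(iii) For some $t$ and $e$ with $\sigma_t(\alpha_t(\omega),a_t(\omega,e))<\eta$, the set $X$ contains both the demand's step-$t$ state vertex for $e$ and the query vertex that follows it.*

To bound (iii), fix $t,e,\omega,\pi$. Let $\mu$ be the density of addresses $z$ for which the step-$t$ vertex $(z,\omega,e)$ lies in $X$. Let $\mu'$ be the corresponding density for $(z,\alpha_t(\omega),a_t(\omega,e),e\oplus\pi)$. By Lemma B.2, both vertices lie in $X$ with probability at most $q^3(\mu\mu'+1/|\mathbb F|)$.

The density $\mu$ does not depend on $\pi$. The mask $e\oplus\pi$ is uniform, so the average of $\mu'$ over $\pi$ is less than $\eta$. Finally, $\mathbb E_\omega\sum_{t,e}\mu\le2\kappa$. Hence (iii) has probability at most
$$2\kappa\eta q^3+q^3TB/|\mathbb F|\le0.1+0.01.$$

Suppose the demand crosses the block inside $X$. If (ii) and (iii) both fail, then every label on its run belongs to the appropriate list, so (i) holds. Thus a crossing inside $X$ exists with probability less than $4/5$.

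The number of blocks that a random demand cannot cross inside $X$ therefore has expectation at least $\Lambda/10$. It never exceeds $\Lambda$, so it is at least $\Lambda/20$ with probability at least $1/20$. ∎

**Directed Steiner Forest.** Take the program from case (a) of Theorem 1.2, with $g$ large, and let $\Lambda=2$. Split each vertex of $D$ into an edge of cost 1, and give all other edges cost 0. By Lemma B.3, the optimum is at most $q^2U$ for satisfiable inputs. By Lemma B.4, it exceeds $q^{10}U$ otherwise. The graph has at most $2B^{35}$ vertices, so the gap is polynomial. This completes the proof of Corollary 1.4.

### B.3 The TC-Spanner Instance

The second line system $(Z',V')$ has range $r'=(\ell\Lambda+1)\Lambda$. Its dimension is the least one for which $|V'|\ge\Lambda|D|$, so $|V'|\le B^{36}$. Put $W=|Z'|^2$.

Replace each vertex $u$ of $D$ by a *gadget* with vertices $(u,i,w)$, where $0\le i\le\Lambda$ and $w\in Z'\times Z'$. The graph $G$ has three kinds of edges.

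- For each $v\in V'$, the vertex $(u,i-1,w)$ points to $(u,i,w+(v,0))$ if $i$ is odd, and to $(u,i,w+(0,v))$ if $i$ is even.
- For each ordinary edge $(u,u')$ of $D$, the vertex $(u,\Lambda,w)$ points to $(u',0,w)$.
- Each bypass arc $(u,u')$ has a new *hub* vertex, with edges from every $(u,\Lambda,w)$ and to every $(u',0,w')$.

The graph is acyclic. It has at most $|D|(\Lambda+1)W+|D|^2\le B^{110}$ vertices, and at most $W(\Lambda|D||V'|+2|D|^2)\le3W^2$ edges. Set $\beta=2q^2UW^2$.

**Lemma B.5 (Sparse Spanner Lemma).** *If $\Pi$ is satisfiable, then $S_{15T\Lambda}(G)\le\beta$.*

*Proof.* Take $X$ from Lemma B.3. For each $u\in X$, add to $G$ all transitive-closure edges of the form $(u,0,w)\to(u,\Lambda,w')$. The result has at most $(|X|+3)W^2\le\beta$ edges.

Call $(u,\Lambda,w)$ a *gate* if $u$ is a junction. Cut an arbitrary path of $G$ at its gates. The first and last pieces have at most $\ell(\Lambda+1)$ edges each. There are at most $\Lambda$ other pieces, and each crosses one block from a junction $u$ to a junction $u'$. We replace each of these by a path with the same endpoints and at most $2\ell$ edges.

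If $(u,u')$ is a bypass arc, use its hub and then an added edge in the gadget of $u'$. This takes three edges.

Otherwise the addresses of $u$ and $u'$ differ by $\ell v$ for some direction $v$, and the piece passes through exactly $\ell$ gadgets. Lemma B.3 gives a path from $u$ to $u'$ inside $X$ with the same number of vertices. All gadgets are identical, so we can follow this path, entering and leaving each gadget at the same $w$-coordinates as the original piece. Each gadget now costs two edges.

The total length is at most $2\ell\Lambda+2\ell(\Lambda+1)\le15T\Lambda$. ∎

**Lemma B.6 (Shortcut Extraction Lemma).** *If $\Pi$ is $q^{24}$-sound, every TC-spanner $\mathcal H$ of $G$ with at most $q\beta$ edges has diameter at least $\Lambda^2/20$.*

*Proof.* The *time* of $(u,i,w)$ is $j\Lambda+i$, where $j$ is the layer of $u$. A *line* is a triple $(w,v_1,v_2)\in(Z')^2\times V'\times V'$. A vertex of time $\theta$ lies *on* this line if its last coordinate is
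$$w+(\lceil\theta/2\rceil v_1,\ \lfloor\theta/2\rfloor v_2).$$

Call an edge of $\mathcal H$ *long* if it joins two gadget vertices whose times differ by at least 2. By Fact B.1, at most one line contains both ends of a long edge. By (3), there are at least $W^2/q^6$ lines. So some line $(w,v_1,v_2)$ contains at most $q^7\beta/W^2=2q^9U\le\kappa U$ long edges. Fix this line.

Let $X$ be the set of vertices $u$ of $D$ whose gadget contains both ends of one of these long edges. Then $|X|\le\kappa U$.

A long edge on the line that joins the gadgets of distinct vertices $u,u'$ *spoils* a demand if some path of the demand visits both $u$ and $u'$. It spoils at most one demand. Indeed, any fixed $u$–$u'$ path can be spliced into a path of each demand it spoils, and its first edge then determines the demand.

So at most $\kappa U$ demands are spoiled, which is less than a $1/20$ fraction. By Lemma B.4, there is an unspoiled demand all of whose paths have at least $\Lambda/20$ vertices outside $X$. Let $u_0$ and $u_1$ be its endpoints.

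In $G$, the vertex $(u_0,0,w)$ reaches $(u_1,\Lambda,w+\frac{r'}2(v_1,v_2))$. Take a shortest path between them in $\mathcal H$, and expand each of its edges into a path of $G$. The resulting path projects to a path of the demand, so it uses no hub. By Fact B.1, all its vertices lie on our line.

This path passes through at least $\Lambda/20$ gadgets outside $X$, taking $\Lambda$ steps in each. None of these steps belongs to the expansion of a long edge, since that edge would either put the gadget in $X$ or spoil the demand. Every other edge accounts for at most one such step. Hence the path in $\mathcal H$ has at least $\Lambda^2/20$ edges. ∎

Lemmas B.5 and B.6 prove Theorem 2.3.

## Appendix C. Proof of the Short Formula Lemma

By the PCP theorem [1], we may assume that $\varphi$ is either satisfiable, or every assignment violates at least a fraction $\gamma_0$ of its clauses, for a constant $\gamma_0>0$. Choose $N=2^{2^\Delta}$ at least as large as its size, and polynomial in it. We assume $N$ is large.

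Fix a prime $p\in(N^4,2N^4]$, and put $s=\lceil7\log N\rceil$. A polynomial of *width $w$* has coefficients in $\mathbb F_p^w$. Its *jet* $J_yf\in\mathbb F_p^{sw}$ lists its first $s$ Taylor coefficients at $y$.

### C.1 Two Algebraic Facts

**Fact C.1 (Kalev and Ta-Shma [17]).** *Let $15\le s<d<p$. Every set $\mathcal F$ of polynomials over $\mathbb F_p$ of degree less than $d$ satisfies*
$$\sum_{y\in\mathbb F_p}|J_y\mathcal F|\ge\Big(p-\frac{d(s+1)}2\,(p|\mathcal F|)^{1/(s+1)}\Big)|\mathcal F|.$$

**Fact C.2 (Polishchuk and Spielman [18]; see [3] for a correction to their key lemma).** *Let $\Gamma$ be a finite subset of a field, with $|\Gamma|>2\delta|\Gamma|+2h$. Let $F_1,F_2$ be functions from $\Gamma\times\Gamma$ to the field, such that every $F_1(\cdot,i)$ and every $F_2(y,\cdot)$ has degree less than $h$. If they differ on less than a $\delta^2$ fraction of $\Gamma\times\Gamma$, then some polynomial of degree less than $h$ in each variable agrees with both on all but a $2\delta^2$ fraction.*

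Fact C.2 applies to any width, by identifying $\mathbb F_p^w$ with $\mathbb F_{p^w}$. We use Fact C.1 in the following form.

**Claim C.3.** *Let $2\le d\le N$ and $4R<N^2$, and let $\Gamma\subseteq\mathbb F_p$ have size at least $8ds^2$. Suppose each $y\in\Gamma$ has a list of at most $R$ jets. Then at most $4R$ polynomials of a given width and degree less than $d$ have their jet in the list for at least half the points of $\Gamma$.*

*Proof.* Suppose $\mathcal F$ consists of $4R+1$ such polynomials. Since $p>|\mathcal F|^2$, some linear combination of the components is injective on $\mathcal F$. Apply Fact C.1 to its image, with degree bound $\max(d,2s)$. As $p|\mathcal F|\le2^s$, we get
$$\sum_y\big(|\mathcal F|-|J_y\mathcal F|\big)\le2ds^2|\mathcal F|.$$
Counting pairs $(f,y)$ whose jet is in the list gives $|\mathcal F||\Gamma|/2\le R|\Gamma|+2ds^2|\mathcal F|$. Hence $|\mathcal F|\le4R$, a contradiction. ∎

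### C.2 The Formula System

**A tree of polynomials.** For $0\le j\le\Delta$, let $d_j=N^{2^{-j}}$ and $\Gamma_j=\{1,\dots,100d_js^2\}\subseteq\mathbb F_p$. A node at level $j$ is intended to hold a polynomial of degree less than $d_j$. The root holds a polynomial of width 1 whose values at $1,\dots,N$ form a satisfying assignment.

Suppose a node at level $j<\Delta$ holds $f$, and put $h=d_{j+1}$. There is a unique $F(X,Y)$ of degree less than $h$ in each variable with $f(X)=F(X,X^h)$. Its *rows* are the polynomials $F(X,i)$. Its *columns* are the polynomials $F_y(Y)=J_yF(\cdot,Y)$, which have $s$ times the width of $f$. We use two identities.

- **(R1)** $J_yF(\cdot,i)=F_y(i)$.
- **(R2)** $J_yf$ is a linear function of $J_{y^h}F_y$, with coefficients determined by $y$ and $h$.

The second holds because $X-y$ divides $X^h-y^h$.

Each node $o$ has a set $P(o)$ of points, with $P(\text{root})=\Gamma_0$. For $o$ at level $j<\Delta$, put $P^+(o)=P(o)\cup\Gamma_j$. Its children are:

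- a row node $o[i]$ for each $i\in\Gamma_j$, with $P(o[i])=P^+(o)$;
- a column node $o\langle y\rangle$ for each $y\in P^+(o)$, with $P(o\langle y\rangle)=\Gamma_j\cup\{y^h\}$.

The tree is small. A row step at level $j$ has $|\Gamma_j|$ choices. A column step has at most $|\Gamma_{j'}|+1$ choices, where $j'$ is the level of the previous column step, or $0$ if there is none. Along a branch, each $\Gamma_j$ is thus charged at most once, apart from one extra charge to $\Gamma_0$. So the number of nodes is at most
$$(\Delta+1)\,2^\Delta\,(|\Gamma_0|+1)\prod_{j<\Delta}(|\Gamma_j|+1)\le N^{3+o(1)}.$$

The variables of the system are the leaves. A label is a polynomial of degree less than 2 and of the leaf's width, which is at most $s^\Delta$. We write labels in binary and pad them to a common length.

**A random formula.** Sample $s^2$ clauses of $\varphi$. For each $j<\Delta$, sample multisets $A_j,A_j',I_j$ from $\Gamma_j$, of sizes $s^2,s^4,s^4$. All samples are independent and uniform.

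We define a subtree of *visited* nodes, each with a set $\hat P(o)\subseteq P(o)$ of *opened* points. The root is opened at the variables of the sampled clauses. If an internal node $o$ at level $j$ is visited, put $\hat P^+(o)=\hat P(o)\cup A_j\cup A_j'$. Then:

- visit $o[i]$ for $i\in I_j$, and open it at $\hat P^+(o)$;
- visit $o\langle y\rangle$ for $y\in\hat P^+(o)$, and open it at $I_j\cup\{y^h\}$.

The formula has a tagged group for each visited leaf, and bits for a claimed jet at each opened point of each visited node. It checks that:

1. the leaf labels are valid and have the claimed jets;
2. at each visited internal node $o$, the claims satisfy (R1) for all $i\in I_j$ and $y\in\hat P^+(o)$, and (R2) for all $y\in\hat P(o)$;
3. the claimed values at the root satisfy the sampled clauses, reading 1 as true and everything else as false.

Each node has $s^{O(1)}$ opened points and visited children. So these checks can be written as a 3CNF formula of size $s^{O(\Delta)}=(\log N)^{O(\log\log N)}$. If $\varphi$ is satisfiable, the intended labels pass every such formula.

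### C.3 Soundness

Suppose $\varphi$ is unsatisfiable, and fix lists of size at most $N$ at the leaves. We define a list $\mathcal L(o)$ for every node, independently of the samples.

At a leaf, it consists of the valid labels in the given list. At level $j<\Delta$, it consists of the polynomials $f$ of the node's width and degree less than $d_j$ such that $F_y\in\mathcal L(o\langle y\rangle)$ for at least half of all $y\in\Gamma_j$. By (R2) and Claim C.3, list sizes grow by a factor of at most 4 per level. So they are all at most $4^\Delta N=N\log^2N$.

**Three likely events.** Fix an internal node $o$ at level $j$. Two distinct rows agree on at most 1% of $\Gamma_j$. Hence the following fails with probability at most $N^{O(1)}100^{-s^2}$.

- **(E1)** For every $i\in\Gamma_j$, distinct members of $\mathcal L(o[i])$ differ at some point of $A_j$.

Fix $A_j$ satisfying (E1). A *seed* $\xi$ is a choice of $g_y\in\mathcal L(o\langle y\rangle)$ for each $y\in A_j$. There are at most $2^{s^3}$ seeds.

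Let $u_i^\xi$ be the member of $\mathcal L(o[i])$ with $J_yu_i^\xi=g_y(i)$ for all $y\in A_j$, if there is one. It is unique by (E1). A column $g\in\mathcal L(o\langle y\rangle)$ *matches $\xi$ at $i$* if $u_i^\xi$ exists and $J_yu_i^\xi=g(i)$. It *fits* $\xi$ if it matches at 99% or more of the points $i\in\Gamma_j$.

These notions do not depend on $I_j$ or $A_j'$. So each of the following fails with probability at most $N^{O(1)}2^{s^3}0.99^{s^4}$.

- **(E2)** For every seed $\xi$ and every $y\in P^+(o)$, each column in $\mathcal L(o\langle y\rangle)$ that matches $\xi$ throughout $I_j$ fits $\xi$.
- **(E3)** For every seed $\xi$, if each $y\in A_j'$ has a column that fits $\xi$, then so do at least 99% of all $y\in\Gamma_j$.

By a union bound, with probability $1-o(1)$ these events hold at all internal nodes.

**Claim C.4 (Decoding Claim).** *Assume these events hold, and take a satisfying assignment of the formula whose leaf labels come from the lists. For every visited node $o$, some $f\in\mathcal L(o)$ has all the jets claimed for $o$.*

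*Proof.* We induct from the leaves, where the claim is check 1. At an internal node of level $j$, induction gives rows $u_i\in\mathcal L(o[i])$ for $i\in I_j$, and columns $g_y\in\mathcal L(o\langle y\rangle)$ for $y\in\hat P^+(o)$. By check 2, they satisfy $J_yu_i=g_y(i)$.

Let $\xi=(g_y)_{y\in A_j}$. Then $u_i=u_i^\xi$ for $i\in I_j$. By (E2), every $g_y$ fits $\xi$. By (E3), at least 99% of all $y\in\Gamma_j$ have a fitting column.

Let $F_1(y,i)=u_i^\xi(y)$. Let $F_2(y,i)$ be the order-zero Taylor component, evaluated at $i$, of a fitting column for $y$. Use zero for missing rows and columns. These functions differ on at most 2% of $\Gamma_j\times\Gamma_j$. Fact C.2, with $\delta=0.15$, gives a polynomial $F$ of degree less than $h$ in each variable that agrees with $F_1$ on at least 95% of the grid.

Distinct rows agree on at most 1% of $\Gamma_j$. So $F(\cdot,i)=F_1(\cdot,i)$ for at least 94% of all $i$. Every column that fits $\xi$, at any point $y$, therefore agrees with $F_y$ on at least 93% of $\Gamma_j$. Both have degree less than $h$, so they are equal.

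It follows that $f=F(X,X^h)$ belongs to $\mathcal L(o)$, and that $g_y=F_y$ for all $y\in\hat P^+(o)$. By (R2) and check 2, $f$ has the claimed jets. ∎

The list $\mathcal L(\text{root})$ does not depend on the sampled clauses. The probability that one of its members satisfies all of them is at most $N^2(1-\gamma_0)^{s^2}=o(1)$. Together with Claim C.4, this shows that any fixed lists pass a random formula with probability $o(1)$.

Finally, output $N^5$ independent random formulas. There are at most $2^{N^{4+o(1)}}$ ways to choose the lists. By Hoeffding's inequality and a union bound, with probability $1-o(1)$ no choice passes more than a quarter of the formulas. This proves Lemma 2.4. ∎
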